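\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assu}[theo]{Assumption}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{nota}[theo]{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\pa}{\partial}
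\newcommand{\Hext}{H_{\rm ext}}

\title{Global control of Schr\"odinger maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove global exact controllability in arbitrarily short time for the
undamped Landau--Lifshitz equation on a torus, with a magnetic field supported
in a region satisfying the geometric control condition. In dimension two, one
smooth state can be steered to another if and only if they have the same
degree. In every dimension, any two smooth null-homotopic states can be joined.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The magnetization of a ferromagnet is a field of unit vectors which precesses
around the local magnetic field. If one keeps only the exchange interaction and
an applied field $\Hext$, its motion is governed by the Landau--Lifshitz
equation
\begin{equation}\label{LL}
\pa_t u=u\times(\Delta u+\Hext),\qquad u(t,\cdot)\colon \T^d\to\Sp^2,
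\end{equation}
where $\T^d=\R^d/2\pi\mathbb{Z}^d$. For $\Hext=0$ this is the Schr\"odinger map
equation. Suppose that the field can be applied only in a fixed part of the
sample. Which states can be reached from a given one, and how long does it take?
A solution is a homotopy, so topology gives a necessary condition. We show that
in dimension two, under the geometric control condition, there is no other
obstruction and no minimal time, however large the data are.

For quasi-linear dispersive equations, exact controllability near an equilibrium
was obtained by Alazard, Baldi and Han-Kwan \cite{ABH} for water waves. Their
work was followed by local results for other fluid models \cite{Zhu,HP,WY} and
for quasi-linear Schr\"odinger equations \cite{BHM,IN}. For semi-linear
Schr\"odinger equations, large data are treated in large time by stabilization
\cite{DGL,La}, and in short time on the circle with bilinear controls \cite{Ne}.
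For geometric equations, the global results closest to ours concern maps defined
on a circle: see Coron--Xiang \cite{CX} for the harmonic map heat flow, and
Coron--Krieger--Xiang \cite{CKX}, who relate the controllability of wave maps to
homotopy. In micromagnetics, control results are known for uniformly magnetized
samples \cite{AB} and for domain walls in a wire \cite{CLT}.

We know of no controllability result for \eqref{LL} with large data in dimension
$d\ge2$, in any time. There are two difficulties. The nonlinearity contains
derivatives, and smooth solutions in the plane can blow up \cite{MRR}, so that
one cannot count on waiting for a damped solution to become small. Moreover
$|u|=1$, which rules out the usual way of acting in short time, namely making
the solution very large.

\subsection{Main result}
An open set $\omega\subset\T^d$ satisfies the \emph{geometric control condition}
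(GCC) if every half-line $\{x+te\,;\,t>0\}$, $e\in\Sp^{d-1}$, meets $\omega$.
For $d=1$ this holds for every non-empty open set. For $d=2$ it holds for the
union of a horizontal and a vertical strip, however thin.

Throughout the paper $s$ is an arbitrary fixed integer with $s>d/2+3$. A
\emph{controlled solution} on $[0,T]$ is a map $u\in C^0([0,T];H^s(\T^d))$, with
values in $\Sp^2$, which solves \eqref{LL} for some
$\Hext\in L^\infty(0,T;H^{s-1}(\T^d))$ vanishing for $x$ outside a compact
subset of $\omega$.

\begin{theo}\label{T1}
Let $d\ge1$ and $T>0$, and let $\omega$ satisfy the GCC. For any two
null-homotopic maps $u_{in},u_{final}\in C^\infty(\T^d;\Sp^2)$ there is a
controlled solution such that $u(0)=u_{in}$ and $u(T)=u_{final}$.
\end{theo}

On the circle every map is null-homotopic. In dimension two we can treat all
homotopy classes.

\begin{theo}\label{T2}
Let $d=2$ and $T>0$, let $\omega$ satisfy the GCC, and let
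$u_{in},u_{final}\in C^\infty(\T^2;\Sp^2)$. There is a controlled solution such
that $u(0)=u_{in}$ and $u(T)=u_{final}$ if and only if
$\deg u_{in}=\deg u_{final}$.
\end{theo}

We also obtain controllability from the boundary. As is customary, no boundary
condition is written, the control being the trace of the solution.

\begin{coro}\label{C3}
Let $\Omega\subset\R^d$ be a smooth bounded domain and $T>0$. Any two
null-homotopic maps in $C^\infty(\overline\Omega;\Sp^2)$ are the values at times
$0$ and $T$ of a solution $u\in C^0([0,T];H^s(\Omega))$ of
$\pa_tu=u\times\Delta u$, $|u|=1$.
\end{coro}

\begin{rema}
$i)$ A controlled solution is determined by $u(0)$ and $\Hext$. Indeed, the
difference $v=u-u'$ of two solutions satisfies
$\pa_tv=u\times\Delta v+v\times(\Delta u'+\Hext)$. Pairing with $v-\Delta v$ and
integrating by parts gives $\frac{d}{dt}\|v\|_{H^1}^2\le C\|v\|^2_{H^1}$.

$ii)$ We give no bound on the size of the control and we do not claim that the
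GCC is necessary. Non-trivial homotopy classes in dimension $d\ge3$ are not
treated.
\end{rema}

\subsection{Strategy of the proof}

Near a constant state, \eqref{LL} linearizes to $\pa_tz=i\Delta z$, whose waves
of frequency $N$ travel at speed $2N$. Here, as in
\cite{ABH}, an unbounded speed of propagation allows one to control a
quasi-linear equation in any time, because the linearized operator can be
conjugated, modulo harmless remainders, to a model for which propagation gives
an $L^2$ estimate. Sobolev estimates then follow by commutation. In \cite{ABH}
this is done for small solutions. We work along solutions with very
large gradients, and we use the fast waves a second time, as a means of acting
outside $\omega$.

\subsubsection*{Step 1: Reduction to a dispersive equation}
In a moving frame, \eqref{LL} becomes a scalar Schr\"odinger equation whose
nonlinearity is of first order.

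\subsubsection*{Step 2: Conjugation}
We add a feedback of order one supported in $\omega$. After conjugation by a
pseudo-differential operator of order $0$, this damping acts on the whole torus.
It gives a gain of half a derivative, which compensates for the derivative in
the nonlinearity. The conjugating operator is of the type introduced by Doi
\cite{Doi}. Smoothing by a localized damping of positive order appears in
\cite{Al,LLR}.

\subsubsection*{Step 3: Transport by a spin wave}
We emit from $\omega$ a wave of frequency $N$ and amplitude $a(t)N^{-1/2}$. It
disappears uniformly as $N\to\infty$, but it leaves a drift in the equation for
the underlying state $w$:
\begin{equation}\label{drift}
\pa_tw=w\times\Delta w+4a(t)^2\pa_1w .
\end{equation}
In \cite{ABH} a time-dependent translation serves to remove a mean drift. Here
we create a drift in order to produce a translation, by any distance and in any
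time. The effect is known in physics as the magnonic spin-transfer torque
\cite{YWW}, and it is an instance of rectification in nonlinear optics
\cite{JMR}. The use of oscillations to generate new directions of motion goes
back, for fluids, to Agrachev and Sarychev \cite{AS}.

\subsubsection*{Step 4: Stability}
This is the main step. The gradient of the wave has size $N^{1/2}$, so the
linearized equation contains a potential of size $N$, and the usual energy
estimate loses a factor $e^{CNt}$. We remove the non-resonant part of this
potential by a second conjugation. The resonant part lives at frequencies close
to $N$, which return to $\omega$ in time $O(1/N)$, and it is dominated by the
damping of Step 2.

\subsubsection*{Step 5: Local controllability}
Near a constant we use Russell's principle \cite{Ru}: a forward and a backward
damped solution are combined by inverting a compact perturbation of the
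identity.

\subsubsection*{Step 6: Conclusion}
In the spirit of Coron's return method \cite{Co}, we translate the state so that
each of its parts passes through $\omega$, where we deform it. This brings the
state close to a constant. Step 5 and reversibility finish the proof.

\subsection{Outline of the paper}
Sections \ref{S2} to \ref{S7} carry out these six steps in order. We use the
classical pseudo-differential calculus on $\T^d$ and the Moser estimates (see
\cite{Ta}), as well as the following existence theorem.

\begin{theo}[Ding--Wang \cite{DW}]\label{TDW}
For every $u_0\in C^\infty(\T^d;\Sp^2)$ there exist $\tau_0>0$ and a solution
$u\in C^\infty([0,\tau_0]\times\T^d;\Sp^2)$ of $\pa_tu=u\times\Delta u$ with
$u(0)=u_0$.
\end{theo}

\section{Reduction to a dispersive equation}\label{S2}

\begin{nota}
We use the normalized measure on $\T^d$ and set $\Lambda=(1-\Delta)^{1/2}$,
$\|\ph\|_\sigma=\|\Lambda^\sigma\ph\|_{L^2}$ and $D=-i\nabla$. The dot product
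on $\mathbb{C}^d$ is bilinear, and $e_1=(1,0,\dots,0)\in\R^d$. On a time interval
$[0,\tau]$ we set
\[
\X^\sigma=C^0([0,\tau];H^\sigma)\cap L^2(0,\tau;H^{\sigma+\frac12}),\qquad
\Y^\sigma=L^2(0,\tau;H^{\sigma-\frac12}).
\]
\end{nota}

\subsection{Moving frames}
Let $\gamma(\nu,\cdot)$, $\nu\in[0,1]$, be a smooth family of maps with values in
$\Sp^2$. Define rotations $Q(\nu,\cdot)\in SO(3)$ by
\begin{equation}\label{Q}
\pa_\nu Q\,v=(\gamma\times\pa_\nu\gamma)\times Qv\quad(v\in\R^3),\qquad
Q|_{\nu=0}=I.
\end{equation}
Then $Q(\nu,\cdot)\gamma(0,\cdot)=\gamma(\nu,\cdot)$, and $Q=I$ at the points
where $\gamma$ does not depend on $\nu$.

Let $w\colon[0,\tau]\times\T^d\to\Sp^2$ be smooth, with $w(0)$ null-homotopic.
Then $w$ is smoothly homotopic to the constant $\mathbf n=(0,0,1)$, and \eqref{Q}
gives a smooth map $R\colon[0,\tau]\times\T^d\to SO(3)$ with $R\mathbf n=w$. We
call $R$ a \emph{frame} along $w$ and we seek $u$ in the form
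\begin{equation}\label{uz}
u=R\,\Sigma(z),\qquad \Sigma(z)=\frac{(2\RE z,\,2\IM z,\,1-|z|^2)}{1+|z|^2},
\qquad z(t,x)\in\mathbb{C}.
\end{equation}
With $\pa_0=\pa_t$, write $R^{-1}\pa_jR\,v=\Omega_j\times v$ for $0\le j\le d$.
In the coordinate $z$, the vector field $v\mapsto\Omega_j\times v$ on $\Sp^2$ is
\[
X_j(z)=\psi_j+i\alpha_jz+\overline{\psi_j}\,z^2,\qquad
\psi_j=\tfrac12(\Omega_j^2-i\Omega_j^1),\quad \alpha_j=\Omega_j^3\in\R .
\]
The letters $X,\psi,\alpha$ denote the vectors with components $1\le j\le d$. A
prime on $X$, or on the polynomial $P$ below, denotes the derivative in $z$.

\begin{lemm}\label{L:eq}
If $u$ is given by \eqref{uz}, then
$\pa_tu-u\times\Delta u=R\,d\Sigma(z)[-i\E(z)]$, where
\begin{equation}\label{E}
\E(z)=i\pa_tz+\Delta z+2X'(z)\cdot\nabla z+P(z)-\frac{2\bar z}{1+|z|^2}\,Y\cdot Y,
\qquad Y=\nabla z+X(z).
\end{equation}
Here $P(z)=iX_0(z)+\sum_{j\ge1}(\pa_jX_j)(z)+X'(z)\cdot X(z)$ is a polynomial in
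$z$ with smooth coefficients.
\end{lemm}

\begin{proof}
Both sides are equivariant under constant rotations, so we may assume that $R=I$
at the point under consideration. Near this point $u=\Sigma(\zeta)$ with
$\zeta=m(z)$, where $m=m_{t,x}$ is the M\"obius map induced by $R(t,x)$. In the
coordinate $\zeta$, the operation $u\times{}$ is the multiplication by $i$ and
the Christoffel symbol is $-2\bar\zeta/(1+|\zeta|^2)$. Hence
$\pa_tu-u\times\Delta u$ is represented by
\[
\pa_t\zeta-i\Big(\Delta\zeta-\frac{2\bar\zeta}{1+|\zeta|^2}\,
\nabla\zeta\cdot\nabla\zeta\Big).
\]
Since $\pa_jm=m'X_j$, we have $\pa_j\zeta=m'(z)(\pa_jz+X_j(z))$. At the point
under consideration $m'=1$, $m''=0$ and $\pa_jm'=X_j'$. Therefore
$\Delta\zeta=\operatorname{div}Y+X'(z)\cdot Y$ there, which gives \eqref{E}.
\end{proof}

\begin{rema}\label{R:control}
If $z\in C^0([0,\tau];H^s)$ and if $\E(z)\in C^0([0,\tau];H^{s-1})$ vanishes
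outside a compact subset of $\omega$, then $u$ is a controlled solution, with
$\Hext=(\pa_tu-u\times\Delta u)\times u$.
\end{rema}

\subsection{A nonlinear estimate}
Let $z_*$ be a smooth function with $|z_*|\le1$. Write
\[
\E(z_*+\ph)=\E(z_*)+d\E(z_*)\ph+\mathcal N(\ph).
\]

\begin{lemm}\label{L:nl}
There is $m=m(s,d)$ such that, for $\ph,\tilde\ph$ in the unit ball of $\X^s$,
\[
\|\mathcal N(\ph)-\mathcal N(\tilde\ph)\|_{\Y^s}\le
C\big(1+\sup_t\|z_*\|_{C^{s+1}}\big)^m
\big(\|\ph\|_{\X^s}+\|\tilde\ph\|_{\X^s}\big)\|\ph-\tilde\ph\|_{\X^s},
\]
where $C$ does not depend on $z_*$.
\end{lemm}

\begin{proof}
By Taylor's formula the difference is a sum of products $G\,\Phi_1\Phi_2$. Up to
complex conjugation, $\Phi_1$ is a derivative of order at most one of
$\ph-\tilde\ph$, and $\Phi_2$ is a derivative of order at most one of $\ph$ or
$\tilde\ph$. The factor $G$ is a polynomial in
$\nabla z_*,\nabla\ph,\nabla\tilde\ph$ whose coefficients are smooth functions of
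$(t,x,z_*,\ph,\tilde\ph)$. Since $s>d/2+1$, derivatives of order at most one map
$\X^s$ into $L^\infty_{t,x}\cap\Y^s$. By the Moser estimates, the latter space is
an algebra and is stable under composition with smooth functions, with bounds
linear in the $\Y^s$ norm.
\end{proof}

\section{The linear equation}\label{S3}

\subsection{Two consequences of the geometric control condition}
By compactness, there exist a real function $\chi\in C_c^\infty(\omega)$ and
$L,c_0>0$ such that
\begin{equation}\label{gcc}
\frac1L\int_0^L\chi(x+te)^2\,dt\ge c_0\qquad\text{for all }
(x,e)\in\T^d\times\Sp^{d-1}.
\end{equation}
We fix $\chi$ and we set $C_0=2/c_0$ and $\D=\chi\Lambda\chi$. The operator $\D$
is real and non-negative, and $\D\ph$ is supported in $\supp\chi$.

Denote by $f^\sharp$ the mean value of $f$ in the variable $x_1$. By \eqref{gcc},
$(\chi^2)^\sharp>0$. Let $\mathcal If$ be the primitive in $x_1$ of
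$f-\chi^2f^\sharp/(\chi^2)^\sharp$ such that $(\mathcal If)^\sharp=0$. The linear
operator $\mathcal I$ preserves smooth periodic functions and real functions, and
\begin{equation}\label{prim}
\pa_1\mathcal If=f\quad\text{outside }\supp\chi .
\end{equation}

\begin{lemm}\label{L:escape}
There is a real function $g\in C^\infty(\T^d\times\Sp^{d-1})$, which does not
depend on $e$ for $e$ near $e_1$, such that
$e\cdot\nabla_xg(x,e)\le-1+C_0\chi(x)^2$.
\end{lemm}

\begin{proof}
Set $\tilde g(x,e)=-C_0\int_0^L(1-t/L)\chi(x+te)^2\,dt$. An integration by parts
and \eqref{gcc} give $e\cdot\nabla_x\tilde g\le-2+C_0\chi^2$. Hence
$e\cdot\nabla_x\tilde g(x,e_1)\le-1+C_0\chi^2$ for $e$ near $e_1$. Take
$g=\varrho(e)\tilde g(x,e_1)+(1-\varrho(e))\tilde g(x,e)$, where
$0\le\varrho\le1$ has small support and equals $1$ near $e_1$.
\end{proof}

\subsection{Conjugation}
Given $\mu\ge1$, we always set $\lambda=2C_0\mu$.

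\begin{prop}\label{P:conj}
There is an invertible pseudo-differential operator $A$, such that $A$ and
$A^{-1}$ are of order $0$, with the following properties.

$i)$ One has $A(i\Delta-\lambda\D)A^{-1}=i\Delta-\mathcal P$, where $\mathcal P$
is of order $1$ and
\begin{equation}\label{garding}
\RE\langle\mathcal Pv,v\rangle\ge\mu\|v\|_{1/2}^2-C\|v\|_0^2 .
\end{equation}

$ii)$ There are $\delta_0\in(0,\frac12]$ and a real function $\gamma(x)$ such
that, for $N$ large, $A\ph=\gamma\ph$ whenever the spectrum of $\ph$ lies in the
ball $|\xi-Ne_1|\le\delta_0N$.
\end{prop}

\begin{proof}
Let $\eta$ be smooth, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set
\[
\mathsf a(x,\xi)=\exp\big(\mu\,\eta(|\xi|/\rho)\,g(x,\xi/|\xi|)\big),\qquad
A\ph=\Op(\mathsf a)\ph=\sum_{\xi}\mathsf a(x,\xi)\hat\ph(\xi)e^{ix\cdot\xi}.
\]
The symbols $\mathsf a^{\pm1}$ are bounded in $S^0_{1,0}$ uniformly in
$\rho\ge1$, and their derivatives in $\xi$ are $O(1/\rho)$. So
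$\Op(\mathsf a)\Op(\mathsf a^{-1})$ and $\Op(\mathsf a^{-1})\Op(\mathsf a)$ are
$I+O(1/\rho)$ in $\mathcal L(L^2)$. Fix $\rho$ large. Then $A$ is elliptic and
invertible on $L^2$, so its inverse is pseudo-differential of order $0$.

We have $i[A,\Delta]=\Op(2\xi\cdot\nabla_x\mathsf a-i\Delta_x\mathsf a)$. Thus the
principal symbol of $\mathcal P$ is
\[
\lambda\chi^2|\xi|-2\mu\,\xi\cdot\nabla_xg\ge2\mu|\xi|,
\]
by Lemma \ref{L:escape}, and \eqref{garding} is G\aa rding's inequality.
Statement $ii)$ holds with $\gamma=\exp(\mu g(x,e_1))$.
\end{proof}

\begin{prop}\label{P:smooth}
Let $V$ be a smooth real vector field on $[0,\tau]\times\T^d$ and let
$\sigma\ge0$. For $\ph_0\in H^\sigma$ and $f\in\Y^\sigma$, the problem
\begin{equation}\label{damped}
\pa_t\ph-i\Delta\ph+V\cdot\nabla\ph+\lambda\D\ph=f,\qquad\ph(0)=\ph_0,
\end{equation}
has a unique solution in $\X^\sigma$, and
$\|\ph\|_{\X^\sigma}\le C(\|\ph_0\|_\sigma+\|f\|_{\Y^\sigma})$. The same constant
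$C$ works on every subinterval of $[0,\tau]$.
\end{prop}

\begin{proof}
Since $V$ is real and $\D\ge0$, the operator $i\Delta-V\cdot\nabla-\lambda\D$ is
dissipative in every Sobolev space, up to a bounded operator. This gives
uniqueness, and existence for smooth data by Friedrichs' method. For smooth data,
$v=A\Lambda^\sigma\ph$ satisfies
\[
\pa_tv=i\Delta v-\mathcal Pv-V\cdot\nabla v+R_0v+A\Lambda^\sigma f,
\]
with $R_0$ of order $0$. By \eqref{garding},
\[
\tfrac12\tfrac{d}{dt}\|v\|_0^2+\mu\|v\|_{1/2}^2\le
C\|v\|_0^2+C\|f\|_{\sigma-1/2}\|v\|_{1/2}.
\]
Gronwall's lemma gives the estimate, and the general case follows by density.
\end{proof}

\section{Transport by a spin wave}\label{S4}

In this section and the next one we make the following assumption.

\begin{assu}\label{A}
The map $w\colon[0,\tau]\times\T^d\to\Sp^2$ is smooth, $w(0)$ is null-homotopic,
and $a\in C_c^\infty((0,\tau))$ is real. Equation \eqref{drift} holds for
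$x\notin\omega_0$, where $\omega_0$ is a compact set with
$\supp\chi\subset\omega_0\subset\omega$.
\end{assu}

Take a frame $R$ along $w$. Multiplying $R$ on the right by the rotation of angle
$\vartheta(t,x)$ about $\mathbf n$ changes $\alpha_1$ into
$\alpha_1+\pa_1\vartheta$. We do so with $\vartheta=\mathcal I(a^2-\alpha_1)$. By
\eqref{prim}, and by Lemma \ref{L:eq} applied with $z=0$, the new frame satisfies
\begin{equation}\label{gauge}
\alpha_1=a^2,\qquad P(0)=4ia^2\psi_1\qquad\text{outside }\omega_0 .
\end{equation}
For a large integer $N$, set
\[
h=\frac1N,\qquad\eps=h^{1/2},\qquad\theta=Nx_1-N^2t,\qquad E=e^{i\theta}.
\]
We seek an approximate solution of the form
\begin{equation}\label{ansatz}
Z=\eps\,(a+hy)E+hb+h^2c,
\end{equation}
where $y,b$ are functions of $(t,x)$ and
$c=\sum_{n\ne0,1}c_n(t,x)e^{in\theta}$.

\begin{prop}\label{P:wkb}
For every $k$ there exist $y,b,c$, polynomial in $\eps$ with smooth coefficients
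independent of $N$, such that the function $z_h(t,x)$ defined by \eqref{ansatz}
satisfies:

$i)$ $z_h(0)=0$ and $\|z_h(\tau)\|_s=O(h)$;

$ii)$ $\|(1-\chi_1)\E(z_h)\|_{\Y^s}=O(h^k)$ for every
$\chi_1\in C^\infty(\T^d)$ equal to $1$ near $\omega_0$.
\end{prop}

\begin{proof}
We treat $\theta\in\T$ as an independent variable, so that $\pa_t$ and $\nabla$
become $\pa_t-h^{-2}\pa_\theta$ and $\nabla+h^{-1}e_1\pa_\theta$. We write
$[\,\cdot\,]_0$ and $[\,\cdot\,]_1$ for the Fourier coefficients of order $0$ and
$1$ in $\theta$, and $[\,\cdot\,]_\perp$ for the sum of the other harmonics.
Below, $O(\eps^j)$ stands for $\eps^j$ times a smooth function of
$\eps,t,x,\theta$ and of finitely many derivatives of $\U=(y,b,c)$.

\medskip
\emph{Step 1: expansion of $\E(Z)$.}
The linear part $i\pa_t+\Delta$ gives exactly
\[
(\pa_\theta^2-i\pa_\theta)c+2i\eps(\pa_1y)E+2h\pa_\theta\pa_1c+(i\pa_t+\Delta)Z,
\]
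because $\pa_\theta^2-i\pa_\theta$ multiplies $e^{in\theta}$ by $n-n^2$. For the
other terms we use
\begin{align*}
(\nabla+h^{-1}e_1\pa_\theta)Z&=i\eps^{-1}aEe_1+i\eps yEe_1
+h(\nabla b+e_1\pa_\theta c)+O(\eps^3),\\
X(Z)&=\psi+i\eps aE\alpha+h(ib\alpha+a^2E^2\bar\psi)+O(\eps^3).
\end{align*}
These give
\begin{align*}
Y\cdot Y={}&-h^{-1}a^2E^2+2i\eps^{-1}a\psi_1E
+\big(\psi\cdot\psi-2a(y+a\alpha_1)E^2\big)\\
&+2i\eps E\big(a(\pa_1b+\pa_\theta c+i\alpha_1b+a^2\overline{\psi_1}E^2)
+y\psi_1+a\,\alpha\cdot\psi\big)+O(h).
\end{align*}
Moreover,
\[
\frac{\bar Z}{1+|Z|^2}=\eps a\bar E+h\bar b+\eps^3(\bar y-a^3)\bar E
+h^2(\bar c-2a^2\bar b-a^2b\bar E^2)+O(\eps^5).
\]
Substituting in \eqref{E}, with $X'(Z)=i\alpha+2Z\bar\psi$, we obtain
\[
\E(Z)=\eps^{-1}\E_{-1}+\E_0+\eps\E_1+h\E_2+O(\eps^3),
\]
where
\begin{align*}
\E_{-1}&=2a(a^2-\alpha_1)E,\\
\E_0&=\big(P(0)-4ia^2\psi_1\big)+\mathcal L_\perp\U+4ia^2\overline{\psi_1}E^2,\\
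\E_1&=(\mathcal L_1\U+f_1)E-2a(\psi\cdot\psi)\bar E,\\
[\E_2]_0&=\mathcal L_0\U+f_0 .
\end{align*}
Here $f_0,f_1$ are smooth functions of $(t,x)$ which do not depend on $\U$, and
\begin{align*}
\mathcal L_\perp\U&=(\pa_\theta^2-i\pa_\theta)c+2a^2\bar bE^2,\\
\mathcal L_1\U&=2i\pa_1y+(4a^2-2\alpha_1)y+2a^2\bar y
-8a\IM(\overline{\psi_1}b),\\
\mathcal L_0\U&=(i\pa_t+\Delta+iV\cdot\nabla)b+m_1b+m_2\bar b
-8ia\psi_1\RE y+2a^2\overline{c_2},
\end{align*}
with $m_1=P'(0)+4a^2\alpha_1-2a^4$, $m_2=-2\psi\cdot\psi$ and the real vector
field
\begin{equation}\label{V}
V=2\alpha-4a^2e_1 .
\end{equation}

By \eqref{gauge}, the function
$\tilde\E=\E(Z)-\eps^{-1}\E_{-1}-(P(0)-4ia^2\psi_1)$ equals $\E(Z)$ outside
$\omega_0$. Notice that $[\E_0]_1=0$ and $[\E_1]_0=0$. Consequently
\begin{equation}\label{res}
\mathcal R(\eps,\U):=\big([\tilde\E]_\perp,\ \eps^{-1}[\tilde\E]_1,\
h^{-1}[\tilde\E]_0\big)=\mathcal R(0,0)+\mathcal L\U+\eps\,\mathcal G(\eps,\U),
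\end{equation}
where $\mathcal L=(\mathcal L_\perp,\mathcal L_1,\mathcal L_0)$. The map
$\mathcal G$ is smooth in $\eps\ge0$ and in $\U$, and it is local in $(t,x)$.

\medskip
\emph{Step 2: the equation $\mathcal L\U=(g_\perp,g_1,g_0)$.}
We solve it outside $\omega_0$, for any smooth right-hand side. There
$\alpha_1=a^2$, so that the second equation reads
\begin{equation}\label{tri}
2\pa_1\RE y=\IM g_1,\qquad
2\pa_1\IM y=4a^2\RE y-8a\IM(\overline{\psi_1}b)-\RE g_1 .
\end{equation}
The system is triangular. First set $\RE y=\frac12\mathcal I(\IM g_1)$. Next, the
first equation gives $c$ in terms of $b$:
\[
c_2=a^2\bar b-\tfrac12g_{\perp,2},\qquad c_n=\frac{g_{\perp,n}}{n-n^2}\quad
(n\ne0,1,2).
\]
The third equation is then a linear Schr\"odinger equation for $b$ on $\T^d$. Its
first order part $iV\cdot\nabla$ is symmetric up to a bounded operator, so it has
a smooth solution with $b(0)=0$. Finally we obtain $\IM y$ by applying
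$\mathcal I$ to the second equation in \eqref{tri}. Observe that $y$ and $c$
vanish at all times at which $a$, $g_\perp$ and $g_1$ vanish.

\medskip
\emph{Step 3: induction.}
Start from $\U=0$ and $j=0$. Suppose that $\mathcal R(\eps,\U)=O(\eps^j)$ outside
$\omega_0$. Let $\mathbf g$ be the Taylor coefficient of $\eps^j$ in
$\mathcal R(\eps,\U)$, which is smooth on the whole torus. Solve
$\mathcal L\U_j=-\mathbf g$ by Step 2. By \eqref{res},
$\mathcal R(\eps,\U+\eps^j\U_j)=O(\eps^{j+1})$ outside $\omega_0$. When we return
to $\theta=Nx_1-N^2t$, each derivative in $x$ costs a factor $h^{-1}$. So $ii)$
holds after finitely many steps.

Let $I_0$ be a neighborhood of $\{0,\tau\}$ on which $a=0$. If $y$ and $c$ vanish
on $I_0$, then $\tilde\E$ does not depend on $\theta$ there. The first two
components of $\mathbf g$ then vanish on $I_0$, and so do the next corrections to
$y$ and $c$. Hence $z_h=hb$ on $I_0$, which gives $i)$.
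\end{proof}

\section{Stability}\label{S5}

\subsection{The linearized equation}
Let $z_h$ be as in Proposition \ref{P:wkb}. From now on
\[
\kappa(t)=2a(t)^2,\qquad\mu=2\sup\kappa+2,\qquad
L_h\ph=-i\,d\E(z_h)\ph+\lambda\D\ph .
\]
Constants denoted by $C$ do not depend on $h$.

\begin{defi}
A family $K=K_h(t)$ of $\R$-linear operators is \emph{admissible} if, uniformly
in $h$ and $t$,
\[
|\langle K\ph,v\rangle|\le C\big(\|\ph\|_0\|v\|_{1/2}+\|\ph\|_{1/2}\|v\|_0
+\eps\|\ph\|_{1/2}\|v\|_{1/2}\big).
\]
\end{defi}

This class contains the families bounded on $L^2$ and those which are $O(\eps)$
from $H^{1/2}$ to $H^{-1/2}$. It is stable under conjugation by $A$.

\begin{lemm}\label{L:lin}
Set $J\ph=E^2\bar\ph$ and let $V$ be given by \eqref{V}. Then
\begin{equation}\label{Lh}
L_h\ph=\pa_t\ph-i\Delta\ph+V\cdot\nabla\ph+\lambda\D\ph-i\kappa NJ\ph-K\ph,
\end{equation}
where $K$ is admissible. Moreover, for some $m=m(s,d)$,
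\begin{equation}\label{crude}
\|i\kappa NJ\ph+K\ph\|_{s-1/2}\le C\eps\|\ph\|_{s+1/2}+Ch^{-m}\|\ph\|_{s-1/2}.
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{E},
$d\E(z)\ph=i\pa_t\ph+\Delta\ph+\beta\cdot\nabla\ph+p\ph+q\bar\ph$, where
\begin{gather*}
\beta=2X'(z)-\frac{4\bar zY}{1+|z|^2},\qquad
q=-\frac{2Y\cdot Y}{(1+|z|^2)^2},\\
p=4\bar\psi\cdot\nabla z+P'(z)+\frac{2\bar z^2\,Y\cdot Y}{(1+|z|^2)^2}
-\frac{4\bar z\,Y\cdot X'(z)}{1+|z|^2}.
\end{gather*}
For $z=z_h$, the expansions of Section \ref{S4} give
\[
\beta=iV+\eps\beta_1,\qquad p=4i\eps^{-1}a\overline{\psi_1}E+p_0,\qquad
q=\kappa NE^2-4i\eps^{-1}a\psi_1E+q_0,
\]
where $\beta_1,p_0,q_0$ are smooth functions of $(\eps,t,x,\theta)$. This is
\eqref{Lh}, with
\[
K\ph=i\eps\beta_1\cdot\nabla\ph
-4aN^{1/2}E\,(\overline{\psi_1}\ph-\psi_1\bar\ph)+i(p_0\ph+q_0\bar\ph).
\]
The last term is bounded on $L^2$. For the second one, the inequality
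$N^{1/2}\le|\xi|^{1/2}+|\xi+Ne_1|^{1/2}$ and Parseval's identity give
\[
N^{1/2}|\langle Ef,v\rangle|\le\|f\|_{1/2}\|v\|_0+\|f\|_0\|v\|_{1/2},
\]
and we apply this with $f=\overline{\psi_1}\ph-\psi_1\bar\ph$. For the first one,
expand $\beta_1$ in Fourier series in $(x,\theta)$. The coefficient of
$e^{i(l\cdot x+n\theta)}$ decreases rapidly in $(l,n)$, and this exponential has
spatial frequency $l'=l+nNe_1$. From
$|\xi|\le|\xi|^{1/2}(|\xi+l'|^{1/2}+|l'|^{1/2})$ we get
\[
|\langle e^{il'\cdot x}\pa_j\ph,v\rangle|\le
\|\ph\|_{1/2}\|v\|_{1/2}+|l'|^{1/2}\|\ph\|_{1/2}\|v\|_0 .
\]
Since $\eps|l'|^{1/2}\le(|l|+|n|)^{1/2}$, summing over $(l,n)$ shows that $K$ is
admissible.

To prove \eqref{crude}, commute $\Lambda^{s-1/2}$ with the coefficients. The
commutators gain one derivative, and the $C^j$ norms in $x$ of the coefficients
are $O(h^{-j-1})$.
\end{proof}

\subsection{Uniform estimates}

\begin{prop}\label{P:L2}
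For $h$ small enough, if $\ph\in\X^s$ and $L_h\ph=f\in\Y^s$, then
\[
\|\ph\|_{\X^0}\le C\big(\|\ph(0)\|_0+\|f\|_{\Y^0}\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: removal of the non-resonant part.}
The antilinear operator $J$ exchanges the frequencies $\xi$ and $2Ne_1-\xi$. It
commutes with real radial functions of $D-Ne_1$ and with multiplication by real
functions. It is an isometry of $L^2$, and its norm on $H^{\pm1/2}$ is
$O(N^{1/2})$. Set $S=\pa_t-i\Delta$. The identity
$|\xi|^2+|2Ne_1-\xi|^2-2N^2=2|\xi-Ne_1|^2$ gives
\begin{equation}\label{SJ}
SJ=JS+2i\,|D-Ne_1|^2J .
\end{equation}
Let $0\le\zeta\le1$ be smooth and radial, equal to $1$ near the origin and
supported in the ball of radius $\delta_0$ given by Proposition \ref{P:conj}. Set
\[
\Pi=\zeta(hD-e_1),\qquad B=-\frac{\kappa N}{2}\,|D-Ne_1|^{-2}(I-\Pi)J,
\]
and let $\dot B$ be defined like $B$, with $\kappa'$ in place of $\kappa$. Then
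\begin{equation}\label{B}
\|B\|_{\mathcal L(L^2)}+\|\dot B\|_{\mathcal L(L^2)}\le Ch,\qquad
\|B\|_{\mathcal L(H^{\pm1/2})}\le C\eps .
\end{equation}
By \eqref{SJ}, $SB=BS-i\kappa N(I-\Pi)J+\dot B$.

The equation for $\ph$ is $S\ph=i\kappa NJ\ph+G\ph+f$, where
$G=-V\cdot\nabla-\lambda\D+K$ is uniformly bounded from $H^{1/2}$ to $H^{-1/2}$.
Therefore $\tilde\ph=(I+B)\ph$ satisfies
\[
S\tilde\ph=i\kappa N\Pi J\tilde\ph+G\tilde\ph+K_1\ph+(I+B)f,
\]
with
\[
K_1=-i\kappa N(\Pi JB+BJ)+\dot B+(BG-GB).
\]
By \eqref{B}, the first two terms of $K_1$ are bounded on $L^2$ and the last one
is $O(\eps)$ from $H^{1/2}$ to $H^{-1/2}$. For $h$ small, $I+B$ and its inverse
are uniformly bounded on $L^2$ and on $H^{\pm1/2}$. Thus $K_1(I+B)^{-1}$ is
admissible.

\medskip
\emph{Step 2: absorption of the resonant part.}
Set $v=A\tilde\ph$. By Proposition \ref{P:conj} $ii)$, $A\Pi=\gamma\Pi$. Since
$J$ commutes with $\Pi$ and $\gamma$, we have $A\Pi J=JA\Pi$, and so
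\[
A\Pi JA^{-1}=J\Pi+J[A,\Pi]A^{-1}.
\]
The commutator $[A,\Pi]$ is $O(h)$ on $L^2$, because the symbol of $\Pi$ does not
depend on $x$ and is Lipschitz with constant $O(h)$. Using also Proposition
\ref{P:conj} $i)$, we get
\[
\pa_tv=i\Delta v-\mathcal Pv-V\cdot\nabla v+i\kappa NJ\Pi v+K_2v+A(I+B)f,
\]
with $K_2$ admissible. If $|\xi-Ne_1|\le N/2$, then $\xi$ and $2Ne_1-\xi$ both
have length at least $N/2$. Hence
\[
N|\langle J\Pi v,v\rangle|\le
N\sum_{|\xi-Ne_1|\le N/2}|\hat v(\xi)|\,|\hat v(2Ne_1-\xi)|\le2\|v\|_{1/2}^2 .
\]
The point is that the constant here does not depend on $\mu$. By \eqref{garding},
\[
\tfrac12\tfrac d{dt}\|v\|_0^2+(\mu-2\kappa-C\eps)\|v\|_{1/2}^2
\le C\big(\|v\|_0+\|f\|_{-1/2}\big)\|v\|_{1/2}.
\]
For $h$ small, $\mu-2\kappa-C\eps\ge1$. We conclude by Young's inequality and
Gronwall's lemma, since the norms of $v$ and $\ph$ in $L^2$ and in $H^{1/2}$ are
uniformly equivalent.
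\end{proof}

In higher norms we can afford to lose a fixed power of $h$.

\begin{coro}\label{C:Hs}
There is $M=M(s,d)$ such that, for $h$ small enough, $\ph_0\in H^s$ and
$f\in\Y^s$, the problem $L_h\ph=f$, $\ph(0)=\ph_0$ has a unique solution in
$\X^s$, and
\[
\|\ph\|_{\X^s}\le Ch^{-M}\big(\|\ph_0\|_s+\|f\|_{\Y^s}\big).
\]
\end{coro}

\begin{proof}
Consider $i\kappa NJ+K$ as a perturbation of \eqref{damped}. On a time interval
of length $\tau'$, its norm from $\X^s$ to $\Y^s$ is at most
$C(\eps+h^{-m}\sqrt{\tau'})$, by \eqref{crude}. Proposition \ref{P:smooth} and a
Neumann series on successive short intervals give existence and uniqueness. On
the whole interval, the same two results give
\[
\|\ph\|_{\X^s}\le C\big(\|\ph_0\|_s+\|f\|_{\Y^s}+\eps\|\ph\|_{\X^s}
+h^{-m}\|\ph\|_{\Y^s}\big).
\]
By interpolation,
$\|\ph\|_{s-1/2}\le h^{m+1}\|\ph\|_{s+1/2}+h^{-(m+1)s}\|\ph\|_0$. We absorb the
terms in $\|\ph\|_{\X^s}$ and bound $\|\ph\|_0$ by Proposition \ref{P:L2}.
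\end{proof}

\subsection{The nonlinear equation}
For a smooth map $u\colon\T^d\to\Sp^2$, let $\mathcal B(u,r)$ be the set of maps
$u'\in H^s(\T^d;\Sp^2)$ such that $\|u'-u\|_s<r$.

\begin{prop}\label{P:track}
Under Assumption \ref{A}, for every $\delta>0$ there is $r>0$ with the following
property. Every element of $\mathcal B(w(0),r)$ is the initial value of a
controlled solution on $[0,\tau]$ such that $u(\tau)\in\mathcal B(w(\tau),\delta)$.
\end{prop}

\begin{proof}
We have $\|z_h\|_{C^{s+1}}\le Ch^{-s-1}$. Increasing $M=M(s,d)$, we may assume
that the constant in Lemma \ref{L:nl}, for $z_*=z_h$, is at most $Ch^{-M}$. Since
$M$ does not depend on the order of the approximation, we can apply Proposition
\ref{P:wkb} with $k=3M+2$. Take $\chi_1\in C_c^\infty(\omega)$ equal to $1$ near
$\omega_0$. Given $\ph_0$ with $\|\ph_0\|_s\le h^k$, we solve
\begin{equation}\label{closed}
\E(z_h+\ph)=\chi_1\E(z_h)-i\lambda\D\ph,\qquad\ph(0)=\ph_0 .
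\end{equation}
This equation is equivalent to
\[
L_h\ph=i(1-\chi_1)\E(z_h)+i\mathcal N(\ph).
\]
Consider the associated fixed point map on the ball of radius $h^{2M+1}$ of
$\X^s$. By Corollary \ref{C:Hs} and Lemma \ref{L:nl}, its values have norm at most
\[
Ch^{-M}\big(h^k+h^{-M}h^{4M+2}\big)\le Ch^{2M+2},
\]
and its Lipschitz constant is at most $Ch$. For $h$ small it has a fixed point.

By \eqref{closed} and Remark \ref{R:control}, $u=R\,\Sigma(z_h+\ph)$ is a
controlled solution. We have $u(0)=R(0)\Sigma(\ph_0)$ and
$\|u(\tau)-w(\tau)\|_s\le Ch$. Fix $h$ so small that $Ch<\delta$. For $r$ small,
every element of $\mathcal B(w(0),r)$ is of the form $R(0)\Sigma(\ph_0)$ with
$\|\ph_0\|_s\le h^k$.
\end{proof}

\section{Local controllability}\label{S6}

\begin{prop}\label{P:local}
Let $\mathbf p\in\Sp^2$ and $\tau>0$. There is $r>0$ such that every element of
$\mathcal B(\mathbf p,r)$ is the initial value of a controlled solution on
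$[0,\tau]$ with $u(\tau)=\mathbf p$.
\end{prop}

\begin{proof}
\emph{Step 1: the damped flows.}
Take $\mu=1$ and $V=0$ in Proposition \ref{P:smooth}. Let
$S_+\colon\ph(0)\mapsto\ph(\tau)$ be the forward flow of
$\pa_t\ph=i\Delta\ph-\lambda\D\ph$. Let $S_-\colon\ph(\tau)\mapsto\ph(0)$ be the
backward flow of $\pa_t\ph=i\Delta\ph+\lambda\D\ph$. The two equations are
exchanged by $\ph(t)\mapsto\overline{\ph(\tau-t)}$, so the estimates of
Proposition \ref{P:smooth} hold for both. We claim that $I-S_-S_+$ is invertible
on $H^s$.

A forward solution with data $y\in H^s$ satisfies
$\|\ph(t)\|_{s+1/2}\le C\|y\|_s$ for some $t\in(0,\tau)$. Applying Proposition
\ref{P:smooth} from this time on, with $\sigma=s+\frac12$, we see that $S_+$ maps
$H^s$ boundedly into $H^{s+1/2}$. So $S_-S_+$ is compact on $H^s$, and it suffices
to prove that $y=S_-S_+y$ implies $y=0$.

Since $S_-$ does not increase the $L^2$ norm, such a $y$ satisfies
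$\|y\|_0\le\|S_+y\|_0$. On the other hand,
\[
\|S_+y\|_0^2+2\lambda\int_0^\tau\|\chi\ph\|_{1/2}^2\,dt=\|y\|_0^2 .
\]
Hence $\chi\ph=0$ and $\ph=e^{it\Delta}y$. Let $y_n$ be the projection of $y$ on
the frequencies $|\xi|^2=n$. For any $v\in L^2$, the function
$\sum_ne^{-int}\langle\chi y_n,v\rangle$ is holomorphic for $\IM t<0$, continuous
up to the real axis, and zero on $(0,\tau)$. It vanishes identically, so
$\chi y_n=0$ for all $n$. As $y_n$ is a trigonometric polynomial, $y_n=0$. This
proves the claim.

\medskip
\emph{Step 2: the linear control problem.}
Given $z_0\in H^s$ and $f\in\Y^s$, let $z^\pm$ solve
\begin{alignat*}{2}
(\pa_t-i\Delta+\lambda\D)z^+&=f,&\qquad z^+(0)&=y,\\
(\pa_t-i\Delta-\lambda\D)z^-&=0,&\qquad z^-(\tau)&=-z^+(\tau).
\end{alignat*}
Write $z^+(\tau)=S_+y+y_f$, where $\|y_f\|_s\le C\|f\|_{\Y^s}$, and choose
$y=(I-S_-S_+)^{-1}(z_0+S_-y_f)$. Then $z=z^++z^-$ satisfies
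\[
\pa_tz-i\Delta z=f+\lambda\D(z^--z^+),\qquad z(0)=z_0,\qquad z(\tau)=0 .
\]
The map $\Theta\colon(z_0,f)\mapsto z$ is linear and bounded from $H^s\times\Y^s$
to $\X^s$.

\medskip
\emph{Step 3: the nonlinear problem.}
Take a constant frame with $R\mathbf n=\mathbf p$. Then
$\E(z)=i\pa_tz+\Delta z+\mathcal N(z)$, where $\mathcal N$ is as in Lemma
\ref{L:nl} with $z_*=0$. For $\|z_0\|_s$ small, the map
$z\mapsto\Theta(z_0,i\mathcal N(z))$ is a contraction of a small ball of $\X^s$.
Its fixed point satisfies $z(0)=z_0$, $z(\tau)=0$ and
$\E(z)=i\lambda\D(z^--z^+)$. We conclude by Remark \ref{R:control}.
\end{proof}

\section{Global controllability}\label{S7}

\subsection{Two elementary motions}
Let $u,u'$ be smooth null-homotopic maps. We write $u\rightsquigarrow u'$ if, for
all $T,\delta>0$, there are $r>0$ and $\tau\in(0,T]$ such that every element of
$\mathcal B(u,r)$ can be steered into $\mathcal B(u',\delta)$ in time $\tau$ by a
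controlled solution. Controlled solutions can be concatenated, so this relation
is transitive. We set $\mathcal T_\ell u=u(\cdot+\ell e_1)$.

\begin{lemm}\label{L:moves}
Let $u$ be smooth and null-homotopic.

$i)$ For every $\ell\ge0$ one has $u\rightsquigarrow\mathcal T_\ell u$.

$ii)$ Let $\gamma(\nu,x)$ be a smooth homotopy from $u$ to $u'$ which does not
depend on $\nu$ for $x$ outside a compact subset of $\omega$. Then
$u\rightsquigarrow u'$.
\end{lemm}

\begin{proof}
Let $\tilde u$ be the solution with data $u$ given by Theorem \ref{TDW}, and let
$\tau\le\tau_0$. For $i)$, choose $a\in C_c^\infty((0,\tau))$ with
$4\int a^2=\ell$ and set
\[
w(t,x)=\tilde u\Big(t,\,x+4e_1\int_0^ta(t')^2\,dt'\Big).
\]
For $ii)$, take $a=0$ and $w(t,x)=Q(t/\tau,x)\tilde u(t,x)$, with $Q$ given by
\eqref{Q}. In both cases Assumption \ref{A} holds and $w(0)=u$. As $\tau\to0$,
$w(\tau)$ converges in $H^s$ to $\mathcal T_\ell u$ in the first case and to $u'$
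in the second. We fix $\tau\le T$ so small that the distance is less than
$\delta/2$, and we apply Proposition \ref{P:track} with $\delta/2$.
\end{proof}

\begin{prop}\label{P:approx}
If $u$ is smooth and null-homotopic, then $u\rightsquigarrow\mathbf p$ for every
$\mathbf p\in\Sp^2$.
\end{prop}

\begin{proof}
Let $\Gamma(\nu,x)$ be a smooth homotopy from $u$ to $\mathbf p$. By the GCC in
the direction $e_1$, there are $0\le\ell_1<\dots<\ell_n$ such that the sets
$\omega+\ell_je_1$ cover $\T^d$. Let $(\varrho_j)$ be a smooth partition of unity
subordinate to this covering. Set $u_0=u$ and
\[
u_j(x)=\Gamma\big(\varrho_1(x)+\dots+\varrho_j(x),x\big),
\]
so that $u_n=\mathbf p$. The homotopy
$\Gamma(\varrho_1+\dots+\varrho_{j-1}+\nu\varrho_j,\cdot)$ joins $u_{j-1}$ to
$u_j$, and it does not depend on $\nu$ outside $\supp\varrho_j$. Since
$\mathcal T_{\ell_j}\varrho_j$ is supported in $\omega$, Lemma \ref{L:moves}
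gives
\[
u_0\rightsquigarrow\mathcal T_{\ell_1}u_0\rightsquigarrow\mathcal T_{\ell_1}u_1
\rightsquigarrow\mathcal T_{\ell_2}u_1\rightsquigarrow\mathcal T_{\ell_2}u_2
\rightsquigarrow\dots\rightsquigarrow\mathcal T_{\ell_n}u_n=\mathbf p.\qedhere
\]
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $r$ be given by Proposition \ref{P:local} with $\mathbf p=\mathbf n$ and
$\tau=T/4$. By Proposition \ref{P:approx} we can steer $u_{in}$ into
$\mathcal B(\mathbf n,r)$ in a time at most $T/4$. We then steer it exactly to
$\mathbf n$, where it stays without control until time $T/2$. In the same way
there is a controlled solution $v$ on $[0,T/2]$ from $-u_{final}$ to
$-\mathbf n$. The map $t\mapsto-v(T-t)$ solves \eqref{LL} on $[T/2,T]$, with the
field $-\Hext(T-t)$ if $\Hext$ is the field of $v$. It joins $\mathbf n$ to
$u_{final}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
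The degree is a homotopy invariant, so the condition is necessary. Assume that it
holds and fix a closed disc $O\subset\omega$. Modifying $u_{in}$ and $u_{final}$
inside $O$, we obtain smooth maps $\tilde u_{in}$ and $\tilde u_{final}$ of degree
zero. They are null-homotopic by Hopf's theorem, so Theorem \ref{T1} gives a
controlled solution $\tilde u$ joining them.

On the boundary of the cylinder $[0,T]\times O$, which is a sphere, consider the
map equal to $u_{in}$ on the bottom, to $u_{final}$ on the top and to $\tilde u$
on the side. The restriction of $\tilde u$ to this sphere has degree zero. Hence
the degree of our map is, up to sign,
\[
(\deg u_{final}-\deg\tilde u_{final})-(\deg u_{in}-\deg\tilde u_{in})=0,
\]
and it extends to the cylinder. We obtain a continuous homotopy $U$ from $u_{in}$
to $u_{final}$ which equals $\tilde u$ outside $O$. Choose a smooth $\R^3$-valued
map $U'$ with $|U'-U|<1/2$ and with the same values as $U$ at $t=0$ and $t=T$.
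Choose $\varrho\in C_c^\infty(\omega;[0,1])$ equal to $1$ near $O$, and set
\[
u=\frac{(1-\varrho)\tilde u+\varrho U'}{|(1-\varrho)\tilde u+\varrho U'|}.
\]
The denominator is at least $1/2$, and $u$ joins $u_{in}$ to $u_{final}$. The
function $\pa_tu-u\times\Delta u$ vanishes outside a compact subset of $\omega$.

It remains to check the regularity of the control. We carry out the construction
with $s+1$ in place of $s$. Then $u$ belongs to $C^0([0,T];H^{s+1})$ and $\pa_tu$
to $L^\infty(0,T;H^{s-1})$. So $\Hext=(\pa_tu-u\times\Delta u)\times u$ belongs to
$L^\infty(0,T;H^{s-1})$, and $u$ is a controlled solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C3}]
The equation is invariant under the scaling $(t,x)\mapsto(L^2t,Lx)$, so we may
assume that $\overline\Omega\subset(-\pi,\pi)^d$. Then
$\omega=\T^d\setminus\overline\Omega$ satisfies the GCC. Each of the two data
extends to a thin neighborhood of $\overline\Omega$, on which it is joined to a
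constant by a smooth homotopy $\Gamma$. Let $\varrho$ be a cut-off function
supported in this neighborhood and equal to $1$ on $\overline\Omega$. Then
$\Gamma(1-\varrho(x),x)$ extends the datum to a smooth null-homotopic map on
$\T^d$. Apply Theorem \ref{T1} and restrict the solution to $\Omega$.
\end{proof}

\end{document}
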